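\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{lemm}[theo]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{\sc Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Minimal self-joinings for time changes of linear flows]{Minimal self-joinings and rank one for time changes of linear flows.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every minimal linear flow on a torus, we determine the critical regularity below which it has a mixing time change with minimal self-joinings. In particular, we characterize the frequencies for which such a time change exists in class $C^\infty$. For almost every linear flow on $\TT^{d+1}$ the critical regularity is $d$, and below it the time change can also be taken of rank one.
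\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Rank one, mixing and minimal self-joinings.}
A measure preserving flow has \emph{minimal self-joinings} if its only ergodic joinings with itself are the product measure and the measures carried by the graphs of its time-$t$ maps. Such a flow has no nontrivial proper factor, and it commutes only with its own time maps \cite{Ru,JR}. For flows, the corresponding property of joinings of any order follows \cite{Ry2,RT}. The main source of examples is the class of mixing rank one systems \cite{Ry1}.

Fayad \cite{F2} found mixing rank one flows among the time changes of linear flows on $\TT^3$. His examples are of class $C^1$. Their frequencies are $(\alpha,\alpha',1)$, with $(\alpha,\alpha')$ in a special set $Y$ of Liouville pairs, recalled in \S\ref{sY}. This raises the question of which linear flows have time changes with minimal self-joinings, and how smooth these can be. We answer it here for all frequencies and in all dimensions.

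Let $d\ge1$ and $D=d+1$, and let $\om=(\alpha,1)\in\RR^D$ have rationally independent coordinates. For a positive continuous function $\ph$ on $\TT^D$, let $T_\ph$ be the flow of the vector field $\om/\ph$. It is uniquely ergodic. Write $\|\cdot\|$ for the distance to $\ZZ$, and for $r>0$ put
\[
\HH_r=\Big\{v\in\TT^D\ :\ \sup_{k\in\ZZ^D\setminus\{0\}}\frac{\|k\cdot v\|}{|k|^r\,|k\cdot\om|}<\infty\Big\}.
\]
These groups increase with $r$, and they contain the line $\LL=\RR\om\subset\TT^D$. Define
\[
r_\om=\sup\{r>0:\HH_r=\LL\}\in[0,\infty],\qquad \sup\emptyset=0 .
\]

\begin{theo}\label{main}
Let $\om$ be any vector as above.
\begin{enumerate}
\item[(a)] If $0<r<r_\om$, there is a function $\ph$ of class $C^r$, arbitrarily $C^r$-close to $1$, such that $T_\ph$ is mixing and has minimal self-joinings. If $r_\om=\infty$, this also holds for $r=\infty$.
\item[(b)] If $r>r_\om$, then for every positive $\ph$ of class $C^r$ the flow $T_\ph$ commutes with an automorphism that moves almost every point off its orbit. Hence $T_\ph$ does not have minimal self-joinings, and it is not both mixing and of rank one.
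\end{enumerate}
In particular, a $C^\infty$ time change with minimal self-joinings exists if and only if $\HH_r=\LL$ for all $r$.
\end{theo}

For typical frequencies we also obtain rank one, up to the critical regularity. Recall that $\om$ is of \emph{Roth type} if $\inf_{k\neq0}|k|^{r}|k\cdot\om|>0$ for every $r>d$. Almost every $\om$ is of Roth type.

\begin{theo}\label{rankone}
If $\om$ is of Roth type, then $r_\om=d$, and for every $r<d$ there is a positive $\ph$ of class $C^r$ such that $T_\ph$ is mixing and of rank one.
\end{theo}

Liouville frequencies can be either worse or better than typical ones.

\begin{theo}\label{examples}
{\rm(a)} If $(\alpha,\alpha')\in Y$ and $\om=(\alpha,\alpha',1)$, then $r_\om=1$.

{\rm(b)} For every $d\ge2$ there are uncountably many $\om$ with $r_\om=\infty$.
\end{theo}

Thus the class $C^1$ in \cite{F2} cannot be replaced by any $C^{1+\e}$ for the frequencies used there, although almost every linear flow on $\TT^3$ has mixing rank one time changes of class $C^{2-\e}$. The vectors in (b) are explicit. We do not treat the critical case $r=r_\om$ or the analytic category, and we do not claim rank one for all $\om$ and all $r<r_\om$.

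\subsection{Time changes of linear flows.}
By Kolmogorov's argument \cite{K}, a sufficiently smooth time change of a Diophantine linear flow is conjugate to a linear flow. On $\TT^2$ no $C^1$ time change is mixing \cite{Ko1}, but H\"older ones can be \cite{Ko2}. On $\TT^3$, analytic mixing time changes were built in \cite{F1}, using frequencies introduced by Yoccoz \cite{Y}. The construction in \cite{F2} modifies these examples. It is remarked there that it can be made smoother in higher dimension.

Minimal self-joinings are also known for certain horocycle flows \cite{Ra}, and for some special flows over circle rotations whose ceiling functions have discontinuities or singularities \cite{FL1,Z}. Ratner's property for discontinuous ceilings over $\TT^2$ is studied in \cite{FL2}. Lifting a translation to the centralizer by solving a cohomological equation, as we do for Theorem \ref{main}(b), is classical. We refer to Conze and Lema\'nczyk \cite{CL}, who also give examples over circle rotations with no nontrivial lift. The point of Theorem \ref{main} is that, up to an arbitrarily small loss of regularity, these lifts are the only obstruction.

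\subsection{Combining random spacers and slow drift.}
Our function $\ph$ is the sum of two parts.

The first part inserts random delays along a sparse sequence of resonances $\kappa_n\in\ZZ^D$. It is a smooth version of the random spacers of Ornstein \cite{O}, used for flows by Prikhod'ko \cite{P}. A concentration inequality controls all pairs of orbits at once. It shows that under any ergodic joining other than the product, $\kappa_n\cdot(y-x)$ tends to $0$ in measure.

The second part is a lacunary trigonometric series whose frequencies detect every $v\notin\LL$. It makes any two distinct orbits drift apart in the direction of the flow. As in Ratner's work \cite{Ra}, the drift must keep a prescribed size during a definite proportion of the time. This can fail when the slopes of several slow harmonics cancel. We show that such cancellations are rare under every joining. The drift then moves $\kappa_n\cdot(y-x)$ away from $0$, and this excludes all the unwanted joinings. It also yields mixing.

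\subsection{Plan of the construction.}
Section \ref{prel} fixes notation and records the effect of one spacer. Section \ref{freq} deals with the arithmetic of $\om$ and proves Theorems \ref{main}(b) and \ref{examples}. In Section \ref{props} we list the properties required of $\ph$. In Section \ref{proof} we derive Theorem \ref{main}(a) from them, and in Section \ref{constr} we construct $\ph$. Theorem \ref{rankone} is proved in Section \ref{secrank}.

\section{Preliminaries.}\label{prel}

\subsection{Time changes.}
Put $S_u\ph(x)=\int_0^u\ph(x+s\om)\,ds$. The flow $T=T_\ph$ is given by
\[
T^{S_u\ph(x)}x=x+u\om ,
\]
a formula that only requires $\ph$ to be continuous and positive. Its invariant probability $\mu=\mu_\ph$ is proportional to $\ph\,dx$. The flow is isomorphic to the special flow over the translation $R_\alpha$ of $\TT^d$ under the ceiling $S_1\ph(\cdot,0)$. Every positive $C^r$ ceiling arises in this way from a $C^r$ function $\ph$.

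In each of our constructions, $\ph$ ranges over a compact set $\FF\subset C^0(\TT^D)$ of functions with mean $1$ and values in $[\frac12,\frac32]$. We have $\int_0^{S_u\ph(x)}f(T^sx)\,ds=S_u(f\ph)(x)$. Unique ergodicity of the linear flow therefore gives, for continuous $f$,
\begin{equation}\label{ue}
S_u\ph(x)=u+o(u),\qquad \frac1t\int_0^tf(T^sx)\,ds=\mu(f)+o(1)
\end{equation}
as $|u|,|t|\to\infty$, uniformly in $x$ and in $\ph\in\FF$.

\subsection{Pairs of orbits.}\label{pairs}
For $z=(x,y)$ set $\Delta(u)=S_u\ph(y)-S_u\ph(x)$. Then
\begin{equation}\label{shear}
T^{S_u\ph(x)}y=T^{-\Delta(u)}(y+u\om).
\end{equation}
Reparametrize $T\times T$ by setting $\Phi^uz=(T^tx,T^ty)$ with $t=S_u\ph(x)$. For $\ph\in\FF$ we get
\begin{equation}\label{drift}
\Phi^uz=\big(x+u\om,\ y+(u+\tau(u))\om\big),\qquad \tfrac23|\Delta(u)|\le|\tau(u)|\le2|\Delta(u)| .
\end{equation}
By unique ergodicity, the self-joinings of $T$ are exactly the $T\times T$-invariant probabilities. If $\nu$ is one of them, then $\tilde\nu=\ph(x)^{-1}\nu$ is a $\Phi$-invariant probability equivalent to $\nu$. We write $\lambda_\nu$ for the law of $y-x$ under $\tilde\nu$.

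\subsection{The rank one property.}\label{defrank}
A flow is of \emph{rank one} if there are towers $\bigsqcup_{0\le t<H_n}T^tB_n$, of measure tending to $1$, such that every measurable set is approximated in measure, as $n\to\infty$, by unions of levels $T^tB_n$. On the torus, this approximation property holds as soon as the diameters of the levels tend uniformly to $0$.

\subsection{Spacers.}
For $n\ge3$, fix a smooth function $\beta_n:\RR\to[0,1]$ supported in $(0,1)$ and equal to $1$ on $[\frac1n,1-\frac1n]$, with $\|\beta_n\|_{C^l}\le C_ln^l$.

\begin{lemm}\label{spacer}
Let $G$ be smooth, and suppose that $\ph+\xi\partial_\om G\in\FF$ for all $\xi\in[0,1]$. Let $T_\xi$ be the corresponding flow. Fix $t\in\RR$ and a point $x$ with $G(x)=0$.
\begin{enumerate}
\item[(i)] If $G(T_\xi^tx)=0$ for one value of $\xi$, then $T_\xi^tx$ does not depend on $\xi$.
\item[(ii)] If $G(T^t_\xi x)=n$ for all $\xi$, then $\int_0^1f(T^t_\xi x)\,d\xi=\mu_\ph(f)+o(1)$ as $n\to\infty$. The error depends only on $n$, on $\FF$ and on the continuous function $f$.
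\end{enumerate}
\end{lemm}

\begin{proof}
We have $T^t_\xi x=x+u\om$, where $u$ is the unique solution of
\[
S_u\ph(x)+\xi G(x+u\om)=t .
\]
This gives (i). In case (ii) it gives $T_\xi^tx=T_0^{t-n\xi}x$, and we apply \eqref{ue}.
\end{proof}

We use McDiarmid's inequality \cite{M}. If $Z$ is a function of independent variables, and changing the $i$-th one changes $Z$ by at most $d_i$, then
\begin{equation}\label{mcd}
\mathbb P\big(|Z-\mathbb EZ|>\e\big)\le2\exp\Big(-2\e^2\big/\sum d_i^2\Big).
\end{equation}

\subsection{Notations.}
The norm $|k|$ is Euclidean, $\{\cdot\}$ is the fractional part, and $A\lesssim B$ means $A=O(B)$. For $v\in\TT^D$ and $k\ne0$ put
\[
[v]_k=\frac{\|k\cdot v\|}{|k\cdot\om|}.
\]
This is subadditive in $v$, and $[u\om]_k\le|u|$. A \emph{weight} is a nondecreasing unbounded function $W:[1,\infty)\to[1,\infty)$. We set
\[
|v|_W=\sup_{k\neq0}\frac{[v]_k}{W(|k|)},\qquad \HH_W=\{v:|v|_W<\infty\}.
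\]

\section{The frequency vector.}\label{freq}

\subsection{Translations that lift to the centralizer.}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Take $r_\om<r_0<r$ and $v\in\HH_{r_0}\setminus\LL$. A $C^r$ function belongs to the Sobolev space $H^{r_0}$. Hence
\[
\hat h(k)=\hat\ph(k)\,\frac{e^{2\pi ik\cdot v}-1}{2\pi i\,k\cdot\om}\quad(k\neq0),\qquad \hat h(0)=0,
\]
defines a real function $h\in L^2$ with $\partial_\om h=\ph(\cdot+v)-\ph$. After changing $h$ on a null set, we have along almost every orbit
\[
h(x+u\om)-h(x)=S_u\ph(x+v)-S_u\ph(x).
\]
Put $\Psi(x)=T^{-h(x)}(x+v)$. Then
\[
\Psi(x+u\om)=T^{S_u\ph(x+v)-h(x+u\om)}(x+v)=T^{S_u\ph(x)}\Psi(x).
\]
So $\Psi$ commutes with $T$, and it preserves $\mu$ by unique ergodicity. Its inverse is the map obtained in the same way from $-v$. Finally, $\Psi(x)-x\in v+\LL$, and this coset is disjoint from $\LL$. The assertion on rank one follows because mixing rank one flows have minimal self-joinings \cite{Ry1}.
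\end{proof}

\subsection{Two lemmas on weights.}

\begin{lemm}\label{proper}
If $\HH_W=\LL$, then $|u\om|_W\to\infty$ as $|u|\to\infty$.
\end{lemm}

\begin{proof}
Suppose not. Taking differences, we find $M$ and $u_n\to\infty$ with $|u_n\om|_W\le M$ and $u_n\om\to0$ in $\TT^D$. The numbers $F_n(k)=[u_n\om]_k/W(|k|)$ are at most $M$. They tend to $0$ when either $n$ or $|k|$ tends to infinity, the other being fixed. We can thus extract inductively a subsequence with the following properties, where $s_n=u_1+\dots+u_n$:
\begin{itemize}
\item the finite sets $\{k:F_n(k)>2^{-n}\}$ are pairwise disjoint;
\item $s_n>n$;
\item $\sum_{i>n}\operatorname{dist}(u_i\om,0)<\operatorname{dist}(s_n\om,[-n,n]\om)$.
\end{itemize}
Then $v=\lim s_n\om$ satisfies $|v|_W\le M+1$ and $v\notin\LL$, a contradiction.
\end{proof}

\begin{lemm}\label{super}
If $r_\om=\infty$, there is a weight $W$ with $\HH_W=\LL$ that grows faster than every power and satisfies $W(Q)\le Q^{\log Q}$ for large $Q$.
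\end{lemm}

\begin{proof}
By Lemma \ref{proper}, there is an increasing sequence $L_n$ such that the compact set
\[
V_n=\{v:[v]_k\le n|k|^n\text{ for all }k\neq 0\}
\]
lies in $[-L_n,L_n]\om$. Choose $\eta_n\downarrow0$ such that $|u|\le2L_{n+1}$ and $\operatorname{dist}(u\om,0)\le2\eta_n$ together imply $|u|\le2^{-n}$. By compactness there are increasing numbers $Q_n\ge e^{n+1}$ with the following property: if $v$ satisfies the inequalities defining $V_n$ for $|k|\le Q_n$, then $v$ is within $\eta_n$ of $V_n$.

Put $W(Q)=Q^n$, where $n$ is the least index with $Q\le Q_n$. If $v\in\HH_W$, then for all large $n$ it is within $\eta_n$ of a point $u_n\om$ with $|u_n|\le L_n$. Hence $|u_{n+1}-u_n|\le2^{-n}$, and $v=(\lim u_n)\om\in\LL$.
\end{proof}

\subsection{The set $Y$.}\label{sY}
A pair $(\alpha,\alpha')$ belongs to $Y$ if, from some index on, the denominators of the convergents of $\alpha$ and $\alpha'$ interlace in a sequence
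\[
(Q_i)=(\dots,q_n,q_n',q_{n+1},\dots)\quad\text{with}\quad Q_{i+1}\ge e^{3Q_i},\quad \gcd(Q_i,Q_{i+1})=1 ;
\]
see \cite[\S3.1]{F2}. Let $\alpha_i\in\{\alpha,\alpha'\}$ be the number to which $Q_i$ belongs. Then $1/(2Q_{i+2})\le\|Q_i\alpha_i\|\le1/Q_{i+2}$.

\begin{proof}[Proof of Theorem \ref{examples}(a)]
By \cite[Theorem 1.1]{F2} there is a mixing rank one time change of class $C^1$, so Theorem \ref{main}(b) gives $r_\om\ge1$. The point $v=(\alpha,0,0)$ is not in $\LL$. We show that $v\in\HH_r$ for every $r>1$.

Let $l,l'$ be integers with $K=\max(|l|,|l'|)$ large. Choose $i$ such that
\[
\frac{Q_{i+1}}{4Q_i}\le K<\frac{Q_{i+2}}{4Q_{i+1}},
\]
and write $l\alpha+l'\alpha'=n\alpha_i+n'\alpha_{i+1}$. Replacing $\alpha_i$ and $\alpha_{i+1}$ by their convergents with denominators $Q_i$ and $Q_{i+1}$ changes this number by less than $1/(2Q_iQ_{i+1})$. If the resulting rational is not an integer, then
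\[
\|l\alpha+l'\alpha'\|\ge\frac1{2Q_iQ_{i+1}}\ge K^{-1-o(1)}.
\]
Otherwise $Q_i$ divides $n$ and $Q_{i+1}$ divides $n'$. Then $\|n\alpha_i\|$ is either $0$ or at least $1/(2Q_{i+2})$, while $\|n'\alpha_{i+1}\|\le K/Q_{i+3}\le1/(4Q_{i+2})$. Hence $\|l\alpha+l'\alpha'\|\ge\frac12\|l\alpha\|$.

In both cases $[v]_k\le K^{1+o(1)}$ for all $k=(l,l',l'')$. The vectors $k$ with bounded $K$ have bounded $[v]_k$.
\end{proof}

\subsection{Frequencies with $r_\om=\infty$.}

\begin{proof}[Proof of Theorem \ref{examples}(b)]
Let $D\ge3$. Take an increasing sequence of integers $A_j\ge2$ with $\log A_{j+1}/\log A_j\to\infty$. Let $k_0,\dots,k_{D-1}$ be the canonical basis, and define
\[
k_{j+D}=k_j-A_jk_{j+1}.
\]
Any $D$ consecutive vectors form a basis of $\ZZ^D$. The cones $\{\om:k_i\cdot\om\ge0\text{ for }j\le i<j+D\}$ decrease with $j$, so they contain a common vector $\om\neq0$. The numbers $\e_j=k_j\cdot\om\ge0$ satisfy
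\[
\e_j=A_j\e_{j+1}+\e_{j+D}.
\]
They are positive, since if one vanished then all the later ones would. We normalize the last coordinate of $\om$ to be $1$. As $A_j=\lfloor\e_j/\e_{j+1}\rfloor$, different sequences give different vectors. We also have
\[
\e_j=A_{j-1}^{-1+o(1)},\qquad |k_j|\le A_{j-D}^{1+o(1)} .
\]
The coordinates of a fixed integer vector $k\neq0$ in the basis $k_j,\dots,k_{j+D-1}$ are at most $A_{j-1}^{1+o(1)}=o(A_j)$. For large $j$, the first nonzero coordinate therefore gives the dominant term of $k\cdot\om$. Thus $k\cdot\om\neq0$.

Now let $v\in\HH_r$, and write $k_j\cdot v\equiv u_j\e_j \pmod 1$ with $|u_j|\lesssim|k_j|^r$. The number
\[
u_j\e_j-A_ju_{j+1}\e_{j+1}-u_{j+D}\e_{j+D}
\]
is an integer. It tends to $0$, because $A_j\e_{j+1}\le\e_j$ and $D\ge3$. So it vanishes for large $j$, which means that
\[
\e_j(u_j-u_{j+1})=\e_{j+D}(u_{j+D}-u_{j+1}).
\]
Since $\e_{j+D}/\e_j\le1/A_{j+D-1}$, this identity shows first that $u_j-u_{j+1}\to0$. It then shows that, for large $j$, the number $\sup_{i\ge j}|u_i-u_{i+1}|$ is at most half of itself. So $u_j$ is eventually equal to a constant $u$, and $v=u\om$.
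\end{proof}

\section{The properties of the function $\ph$.}\label{props}

The following proposition is proved in Section \ref{constr}.

\begin{prop}\label{P}
Assume that $0<r<r_\om$ or that $r=r_\om=\infty$, and let $\rho_*>0$. There is a function
\[
\ph=1+\sum_{j\ge1}\ph_j,\qquad \ph_j(x)=c_j\big(\cos(2\pi k_j\cdot x)+p_j(k_j\cdot x)\big),
\]
with the properties below. Here $c_j>0$, $k_j\in\ZZ^D$, the numbers $\e_j=k_j\cdot\om$ are positive and tend to $0$, and each $p_j\in C^\infty(\TT)$ has mean zero.
\begin{enumerate}
\item[(P.1)] $\ph$ is of class $C^r$, it is as $C^r$-close to $1$ as we wish, and $\frac12\le\ph\le\frac32$.
\item[(P.2)] We have $\sum_j\rho_j^{1/4}\le\rho_*$, where
\[
\rho_j=c_j+\|p_j\|_{C^2}+\sum_{l\ne j}\min\Big(\frac{\e_l}{\e_j},\frac{\e_j}{\e_l}\Big)^{1/2}.
\]
\item[(P.3)] Put $a_j(v)=c_j[v]_{k_j}$ and $a(v)=\sup_ja_j(v)$. Then $a(v)=\infty$ for every $v\notin\LL$, and $a(u\om)\to\infty$ as $|u|\to\infty$.
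\item[(P.4)] There is a subsequence $(\kappa_n)$ of $(k_j)$ such that, for every ergodic self-joining $\nu\neq\mu\times\mu$ of $T_\ph$, we have $\|\kappa_n\cdot(y-x)\|\to0$ in $\nu$-measure.
\end{enumerate}
\end{prop}

\section{Proof of minimal self-joinings and of mixing.}\label{proof}

Let $\ph$ be given by Proposition \ref{P}, where $\rho_*$ is a sufficiently small absolute constant. All implicit constants in this section are absolute.

Fix $z=(x,y)$ and write $a_j=a_j(y-x)$. We have $\Delta=\sum_j\Delta_j$, where $\Delta_j(u)=S_u\ph_j(y)-S_u\ph_j(x)$. The function $\Delta_j$ has period $1/\e_j$ and vanishes at $0$. Direct computation gives
\begin{equation}\label{harm}
\begin{gathered}
\Delta_j(u)=b_j\big(\cos(2\pi\e_ju+\theta_j)-\cos\theta_j\big)+e_j(u),\qquad \tfrac2\pi a_j\le b_j\le a_j,\\
|e_j(u)|\lesssim\rho_ja_j\|\e_ju\|,\quad |e_j'|\lesssim\rho_ja_j\e_j,\quad
|\Delta_j'|\lesssim a_j\e_j,\quad|\Delta_j''|\lesssim a_j\e_j^2,
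\end{gathered}
\end{equation}
where $e_j$ is the contribution of $p_j$. Note that $a_j\e_j\le c_j$. The total slope of the harmonic $j$ and of the slower ones is
\[
\sigma_j(z)=\sum_{\e_l\le\e_j}\Delta_l'(0)=\sum_{\e_l\le\e_j}\big(\ph_l(y)-\ph_l(x)\big).
\]

\subsection{Step 1. Slopes rarely cancel.}

\begin{defi}
The index $j$ is \emph{dominant} at $z$ if $a_j>0$ and
\[
a_l\le a_j\ \text{ whenever }\e_l>\e_j,\qquad a_l\e_l^{3/2}\le a_j\e_j^{3/2}\ \text{ whenever }\e_l<\e_j .
\]
We denote by $E_j$ the set of $z$ at which $j$ is dominant and $|\sigma_j(z)|\le\rho_j^{1/2}a_j\e_j$.
\end{defi}

The condition on the slower harmonics implies
\begin{equation}\label{curv}
\sum_{\e_l<\e_j}|\Delta_l''|\lesssim\rho_ja_j\e_j^2 .
\end{equation}

\begin{lemm}\label{rare}
For every self-joining $\nu$ we have $\tilde\nu(E_j)\lesssim\rho_j^{1/4}$.
\end{lemm}

\begin{proof}
Put $M=\lfloor\rho_j^{-1/4}\rfloor$. We first find times $q_0,\dots,q_{M-1}$ such that
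\begin{equation}\label{frozen}
|\e_jq_i-i/M|\le\rho_j,\qquad\|\e_lq_i\|\le\rho_l\ \text{ whenever }\e_l>\e_j .
\end{equation}
Start from $i/(M\e_j)$. Go through the finitely many $\e_l>\e_j$ in increasing order, and each time move to the nearest multiple of $1/\e_l$. This move has length at most $1/(2\e_l)$, so \eqref{frozen} follows from the definition of the numbers $\rho_l$.

Suppose that $z$ and $\Phi^qz$ both lie in $E_j$, where $q=q_i-q_{i'}$. Note that $|q|\le1/\e_j$. The quantities $a_l$, $\Delta_l$ and $\theta_l$ below refer to $z$. By \eqref{curv} and the bound on $\sigma_j(z)$,
\begin{equation}\label{slope}
\sum_{\e_l\le\e_j}\Delta_l'(u)=\Delta_j'(u)-\Delta_j'(0)+O(\rho_j^{1/2}a_j\e_j)\qquad\text{for }|u|\le1/\e_j .
\end{equation}
So these harmonics contribute $O(a_j)$ to $\Delta(q)$. By \eqref{frozen} and dominance, the faster ones contribute $O(\sum_l a_j\rho_l)=O(a_j)$. By \eqref{drift}, $|\tau(q)|\lesssim a_j$.

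It follows that the value of $a_j$ at $\Phi^qz$ is at most $a_j+c_j|\tau(q)|\lesssim a_j$. Moreover $|\partial_\om\ph_l|\lesssim c_l\e_l$ and $\sum_{\e_l\le\e_j}c_l\e_l\le\rho_j\e_j$, so
\[
\sigma_j(\Phi^qz)=\sum_{\e_l\le\e_j}\Delta_l'(q)+O(\rho_ja_j\e_j).
\]
Since $\Phi^qz\in E_j$, we deduce from \eqref{slope} and \eqref{harm} that
\[
\big|\sin(\pi\e_jq)\cos(\pi\e_jq+\theta_j)\big|\lesssim\rho_j^{1/2}.
\]
Thus $\e_jq$ lies, modulo $1$, within $O(1/M)$ of one of two points determined by $z$. For given $z$ and $i'$ this leaves $O(1)$ values of $i$.

Consequently each point belongs to $O(1)$ of the $M$ sets $\Phi^{-q_i}E_j$. All these sets have the same $\tilde\nu$-measure, and the lemma follows.
\end{proof}

\subsection{Step 2. The drift keeps its size.}
For $U>0$, let $\|\cdot\|_p$ be the $L^p$ norm for the normalized Lebesgue measure on $[0,U]$.

\begin{lemm}\label{moment}
There are absolute constants $K$ and $C$ with the following property. For every finite set $F$ of indices there is $C_F$ such that, for all $z\notin\bigcup_{j\notin F}E_j$ and all $U>0$,
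\[
\|\Delta\|_4+\max_{\e_lU>K}a_l\ \le\ C\|\Delta\|_2+C_F .
\]
\end{lemm}

\begin{proof}
We first choose $K$ large, and then $\rho_*$ small. In particular, any two of the $\e_l$ differ by a factor of at least $K$. Call $l$ \emph{fast} if $\e_lU>K$, and \emph{slow} otherwise. Let $A$ be the maximum of $a_l$ over the finitely many fast indices, with $A=0$ if there are none. Let $j$ maximize $a_l\e_l^{3/2}$ among the slow indices. Write
\[
\Delta=\Lambda+\Pi+\mathcal E,\qquad \Lambda(u)=\sum_{l\text{ fast}}b_l\cos(2\pi\e_lu+\theta_l),
\]
where
\[
\Pi(u)=-\Lambda(0)+\Delta_j(u)-e_j(u)+u\sum_{\e_l<\e_j}\Delta_l'(0).
\]
The remainder $\mathcal E$ consists of the $e_l$ for fast $l$, of $e_j$, of the slow $\Delta_l$ with $\e_l>\e_j$, and of the nonlinear parts of the $\Delta_l$ with $\e_l<\e_j$. For the third group, the choice of $j$ gives $a_l\e_l\le a_j\e_j(\e_j/\e_l)^{1/2}$. For the fourth it gives \eqref{curv}. Hence
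\begin{equation}\label{err}
\|\mathcal E\|_\infty\lesssim\rho_*A+K\rho_ja_j\e_jU,\qquad \Pi'(0)=\sigma_j(z)+O(\rho_ja_j\e_j).
\end{equation}

Put $\lambda=\e_jU\le K$. In the variable $s=u/U\in[0,1]$, the function $\Pi$ belongs to the span of $1$, $s$, $\cos2\pi\lambda s$ and $\sin2\pi\lambda s$. Therefore
\begin{equation}\label{findim}
\|\Pi\|_\infty\lesssim\|\Pi\|_2,\qquad U\|\Pi'\|_\infty\lesssim\max(1,\lambda)\|\Pi\|_2 .
\end{equation}
The constants are uniform in $\lambda\in(0,\infty)$. Indeed, as $\lambda\to0$ this space has a basis converging in $C^1$ to $1,s,s^2,s^3$, and as $\lambda\to\infty$ the Gram matrix of the four functions above has an invertible limit.

In the variable $s$, the frequencies of $\Lambda$ are at least $K\max(1,\lambda)$, and their successive ratios are at least $K$. Put $V=(\sum_{l\text{ fast}}b_l^2)^{1/2}$. Expanding the square, and integrating by parts with \eqref{findim}, we get
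\[
\|\Lambda\|_2^2=\big(\tfrac12+O(K^{-1})\big)V^2,\qquad|\langle\Lambda,\Pi\rangle|\lesssim K^{-1}V\|\Pi\|_2 .
\]
We also have the classical lacunary estimate $\|\Lambda\|_4\lesssim V$ (compare \cite[Ch.~V]{Zy}). To see it, majorize the indicator of $[0,1]$ by a nonnegative function whose Fourier transform is supported in $[-1,1]$. Then note that four of our frequencies satisfy $|\lambda_1+\lambda_2-\lambda_3-\lambda_4|\le1$ only if $\{\lambda_1,\lambda_2\}=\{\lambda_3,\lambda_4\}$.

We now fix $K$ large enough, and allow the constants to depend on it. With $H=\|\Lambda+\Pi\|_2$ we obtain $V+\|\Pi\|_2\lesssim H$, and so
\[
\|\Lambda+\Pi\|_4+A+U|\Pi'(0)|\lesssim H .
\]
It remains to bound the term $\rho_ja_j\e_jU$ in \eqref{err}, and we may assume $a_j>0$. There are three cases.
\begin{itemize}
\item If $j$ is not dominant, then $a_l>a_j$ for some $l$ with $\e_l>\e_j$. By the choice of $j$, this $l$ is fast. The term is then $O(\rho_jA)=O(\rho_jH)$.
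\item If $j$ is dominant and $j\notin F$, then $z\notin E_j$. Hence $|\Pi'(0)|\ge\frac12\rho_j^{1/2}a_j\e_j$, and the term is $O(\rho_j^{1/2}H)$.
\item If $j\in F$, the term is $O(M_F)$, where $M_F=\max_{l\in F}c_l/\e_l$.
\end{itemize}
For small $\rho_*$ we conclude that $\|\mathcal E\|_\infty\le H/2+O(M_F)$. Therefore $H\le2\|\Delta\|_2+O(M_F)$, and the lemma follows.
\end{proof}

\begin{prop}\label{spread}
There is an absolute constant $\gamma\in(0,1)$ such that, for every $b>0$, the following holds for all sufficiently large $\Theta$. Let $\nu$ be any self-joining with $a(v)>\Theta/\gamma$ for $\lambda_\nu$-almost every $v$. Let $A,B\subset\TT^D$ be Borel sets with
\[
A+s\om\subset B\quad\text{whenever}\quad\gamma\Theta\le|s|\le\Theta/\gamma .
\]
Then $\lambda_\nu(B)\ge\gamma\,(\lambda_\nu(A)-b)$.
\end{prop}

\begin{proof}
By Lemma \ref{rare} and (P.2), there is a finite set $F$, independent of $\nu$, such that $E=\bigcup_{j\notin F}E_j$ has $\tilde\nu(E)\le b$. Let $\Theta>C_F$, and take $z\notin E$ with $a(y-x)>(C+1)\Theta$.

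Every index is fast once $U$ is large enough. So Lemma \ref{moment} gives $\|\Delta\|_2>\Theta$ for some $U$. On the other hand, $\|\Delta\|_2$ depends continuously on $U$ and tends to $0$ with $U$. Hence there is a $U$ for which
\[
\|\Delta\|_2=\Theta,\qquad\|\Delta\|_4\le(C+1)\Theta .
\]
Apply the Paley--Zygmund and Chebyshev inequalities together with \eqref{drift}. For a small absolute constant $\gamma\le1/(C+1)$, we get $\gamma\Theta\le|\tau(u)|\le\Theta/\gamma$ on a proportion at least $\gamma$ of $[0,U]$.

If moreover $y-x\in A$, then for these $u$ the difference of the coordinates of $\Phi^uz$ lies in $B$. By the maximal ergodic inequality for $\Phi$, the set of points $z$ admitting such a $U$ has $\tilde\nu$-measure at most $\lambda_\nu(B)/\gamma$. We have just shown that its measure is at least $\lambda_\nu(A)-b$.
\end{proof}

\subsection{Step 3. Minimal self-joinings.}
Let $\nu\neq\mu\times\mu$ be an ergodic self-joining. The set $\{y-x\in\LL\}$ is invariant. Suppose that it is $\nu$-null. Then $a(v)=\infty$ for $\lambda_\nu$-almost every $v$, by (P.3). Put
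\[
A_n=\{v:\|\kappa_n\cdot v\|<\gamma^2/4\},\qquad B_n=\TT^D\setminus A_n,\qquad\Theta_n=\frac{\gamma}{2\,\kappa_n\cdot\om}.
\]
Then $\Theta_n\to\infty$. If $\gamma\Theta_n\le|s|\le\Theta_n/\gamma$, then $\gamma^2/2\le|s\,\kappa_n\cdot\om|\le1/2$, and so $A_n+s\om\subset B_n$. Proposition \ref{spread} gives, for large $n$,
\[
\lambda_\nu(B_n)\ge\gamma\big(\lambda_\nu(A_n)-\tfrac12\big).
\]
This is impossible, since $\lambda_\nu(B_n)\to0$ by (P.4).

Therefore $y=T^{t(x,y)}x$ for $\nu$-almost every $(x,y)$. The function $t(x,y)$ is invariant, hence constant, and $\nu$ is carried by the graph of a time map. So $T$ has minimal self-joinings.

\subsection{Step 4. Mixing.}
Let $\nu_t$ be the image of $\mu$ under $x\mapsto(x,T^tx)$. Suppose that $\nu_{t_n}$ converges weakly to some $\nu\ne\mu\times\mu$, with $t_n\to\infty$. By Step 3 and ergodic decomposition, $\lambda_\nu(\LL)>0$. Choose $S$ with $\lambda_\nu([-S,S]\om)=2b>0$.

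Take $\Theta\ge2S/\gamma$ large enough for Proposition \ref{spread}, and set
\[
I_\Theta=\{s\om:\gamma\Theta/2\le|s|\le2\Theta/\gamma\}.
\]
Let $A$ be the open $\eta$-neighborhood of $[-S,S]\om$, and let $B$ be the closed $\eta$-neighborhood of $I_\Theta$. We have $T^{t_n}x-x=u\om$ with $u\ge2t_n/3$. By (P.3), Proposition \ref{spread} applies to $\nu_{t_n}$, $A$ and $B$ for large $n$. Letting $n\to\infty$ and then $\eta\to0$, we obtain
\[
\lambda_\nu(I_\Theta)\ge\gamma b .
\]
This holds for all large $\Theta$, and infinitely many of the sets $I_\Theta$ are pairwise disjoint. That is a contradiction. Hence $\nu_t\to\mu\times\mu$, which means that $T$ is mixing. This proves Theorem \ref{main}(a), given Proposition \ref{P}. \qed

\section{Construction of $\ph$.}\label{constr}

\subsection{Few resonances suffice at each scale.}

\begin{lemm}\label{few}
For every $\delta>0$ there are $N_0$ and $C$ with the following property. For each $R\ge2$ there is a set $\KK(R)$ of at most $N_0$ nonzero integer vectors, of norm at most $CR$, such that
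\[
[v]_k\le CR^\delta\max_{b\in\KK(R)}[v]_b\qquad\text{for all }v\in\TT^D\text{ and }0<|k|\le R .
\]
\end{lemm}

\begin{proof}
Choose $e_1,\dots,e_D$ successively, so that $e_i$ minimizes $|k\cdot\om|$ among the integer vectors of norm at most $R$ outside the span of $e_1,\dots,e_{i-1}$. Given $0<|k|\le R$, let $i$ be the least index such that $k$ lies in the span of $e_1,\dots,e_i$. By Cramer's rule, the coefficients of $k$ are at most $R^D$ in absolute value. So
\[
|e_i\cdot\om|\le|k\cdot\om|\le DR^D|e_i\cdot\om| .
\]
The values $|k\cdot\om|$ are therefore covered by intervals $[\e R^{-\delta},\e]$ whose number is bounded in terms of $D$ and $\delta$.

For each of these intervals, consider the Euclidean norm
\[
\mathcal N(k)=\big(|k|^2/R^2+|k\cdot\om|^2/\e^2\big)^{1/2}.
\]
By Hermite's reduction theorem, $\ZZ^D$ has a basis $b_1,\dots,b_D$ such that $\prod\mathcal N(b_i)$ is at most $C_D$ times the covolume of $\ZZ^D$ for this norm. Cramer's rule and Hadamard's inequality then give $|n_i|\mathcal N(b_i)\le C_D\mathcal N(k)$ for $k=\sum n_ib_i$.

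Suppose that $|k|\le R$ and $|k\cdot\om|\in[\e R^{-\delta},\e]$. Then $n_i=0$ unless $|b_i|\le2C_DR$, and $|n_i||b_i\cdot\om|\le2C_D\e$. Thus
\[
\|k\cdot v\|\le\sum_i|n_i||b_i\cdot\om|\,[v]_{b_i}\le2DC_D\,R^\delta|k\cdot\om|\max_{n_i\neq0}[v]_{b_i}.
\]
We let $\KK(R)$ consist of all these basis vectors that have norm at most $2C_DR$.
\end{proof}

\subsection{The lacunary series.}
If $r<r_\om$, take $r<r'<r_\om$ and $W(Q)=Q^{r'}$, and choose $\delta>0$ with
\[
5\delta+(1+\delta)r<r'/(1+\delta).
\]
If $r=r_\om=\infty$, take $W$ from Lemma \ref{super} and any $\delta>0$. In both cases $\HH_W=\LL$. Put $R_m=2^{(1+\delta)^m}$, and let $m_0$ be large.

Go through the stages $m=m_0,m_0+1,\dots$, and at stage $m$ go through the vectors $b\in\KK(R_m)$. Normalize each of them so that $b\cdot\om>0$. For each $b$, select two vectors $pb$ and $p'b$, where $p$ is a power of $2$, $p'$ is a power of $3$, and $p,p'\le R_m^\delta$. We require that, for each newly selected vector $k$, the number $k\cdot\om$ differ by a factor of at least $2^m$ from all the earlier ones. This is possible. There are at most $2N_0m$ earlier vectors, each of them excludes at most $2m+1$ powers, and at least $\delta(1+\delta)^m/2$ powers are available.

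Give the vectors selected at stage $m$ the coefficient
\[
c=R_m^{4\delta}/W(R_{m-1}),
\]
and keep only those that satisfy
\begin{equation}\label{keep}
k\cdot\om\le c\,R_m^{-\delta}.
\end{equation}
The vectors that are kept are the $k_j$, and their coefficients are the $c_j$. If $k_j$ comes from stage $m$, then $|k_j|\lesssim R_m^{1+\delta}$, and
\begin{equation}\label{sizes}
c_j|k_j|^r\lesssim R_m^{-\delta},\qquad\sum_{l\ne j}\min\Big(\frac{\e_l}{\e_j},\frac{\e_j}{\e_l}\Big)^{1/2}\lesssim m2^{-m/2}.
\end{equation}
When $r=\infty$, the first bound holds with any finite exponent in place of $r$.

\begin{proof}[Proof of {\rm(P.3)}]
Write $1=np+n'p'$ with $|n|\le p'$ and $|n'|\le p$. This gives
\[
[v]_b\le pp'\big([v]_{pb}+[v]_{p'b}\big).
\]
Let $R_{m-1}<|k|\le R_m$ with $m\ge m_0$. By Lemma \ref{few},
\[
\frac{[v]_k}{W(|k|)}\lesssim R_m^{-\delta}\max_{k'}c\,[v]_{k'},
\]
where $k'$ runs over the vectors selected at stage $m$. A vector $k'$ that violates \eqref{keep} has $c[v]_{k'}\le R_m^\delta$. The finitely many $k$ with $|k|\le R_{m_0-1}$ have bounded $[v]_k$. Hence
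\[
|v|_W\le C\big(1+a(v)\big)\qquad\text{for all }v\in\TT^D .
\]
Now (P.3) follows from $\HH_W=\LL$ and Lemma \ref{proper}.
\end{proof}

In particular there are infinitely many $k_j$, and $\e_j\to0$ by \eqref{keep}.

\subsection{The random spacers.}
Choose a subsequence $\kappa_n=k_{j(n)}$, $n\ge3$, such that $t_n=1/\e_{j(n)}\ge e^n$. Put $N_n=\lfloor\log^2t_n\rfloor$. The torus is the union of the $N_n$ \emph{strips}
\[
\big\{x:\ i\le N_n\{\kappa_n\cdot x\}<i+1\big\},\qquad0\le i<N_n .
\]
The function $G_{n,i}(x)=n\beta_n(N_n\{\kappa_n\cdot x\}-i)$ is smooth and supported in the $i$-th strip. Let $\xi_{n,i}$ be independent variables, uniform on $[0,1]$, and define
\[
\ph=1+\sum_jc_j\cos(2\pi k_j\cdot x)+\sum_{n,i}\xi_{n,i}\,\partial_\om G_{n,i}.
\]
This has the form required in Proposition \ref{P}, with $p_j=0$ unless $j$ is one of the $j(n)$.

\begin{proof}[Proof of {\rm(P.1)} and {\rm(P.2)}]
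Let $j=j(n)$ come from stage $m$. Since $n\le\log t_n$, we have for each $l$ and all values of the variables
\[
\|p_j\|_{C^l}\le C_l\,\frac{\e_j}{c_j}\Big(\log\frac1{\e_j}\Big)^{3l+4}\le C_l'\,R_m^{-\delta}(\log R_m)^{6l+8}.
\]
The second inequality uses \eqref{keep}, the bound $W(Q)\le Q^{\log Q}$, and the monotonicity of $\e\log^{3l+4}(1/\e)$ near $0$. Each stage contains at most $2N_0$ vectors. Together with \eqref{sizes}, this gives (P.1) and (P.2) when $m_0$ is large.
\end{proof}

The possible functions $\ph$ thus form a compact family $\FF$ as in Section \ref{prel}. The contribution to $\ph$ of the variables of index $n$ tends uniformly to $0$.

\begin{lemm}\label{allpairs}
Almost surely, for all continuous $f,g$ and all $c>0$,
\[
\sup_{\|\kappa_n\cdot(y-x)\|\ge c}\ \Big|\frac1{t_n}\int_0^{t_n}g(T^sx)f(T^sy)\,ds-\mu(g)\mu(f)\Big|\longrightarrow0 .
\]
\end{lemm}

\begin{proof}
By separability we may fix $f$, $g$ and $c$. Fix also a large $n$ and a pair with $\|\kappa_n\cdot(y-x)\|\ge c$. Call $\xi_{n,i}$ \emph{free} if the $i$-th strip contains neither $x$ nor $y$. We condition on all the variables, of all indices, other than these free ones. Let $T_0$ and $\mu_0$ be the flow and the measure obtained by setting the free variables to $0$. Put
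\[
Z=\frac1{t_n}\int_0^{t_n}g(T^sx)\big(f(T^sy)-\mu_0(f)\big)\,ds .
\]
By \eqref{ue}, $|Z|$ differs by $o(1)$ from the absolute value in the statement. All our estimates are uniform in the pair and in the conditioning.

Along an orbit, the coordinate $\kappa_n\cdot x$ increases at a speed between $2/(3t_n)$ and $2/t_n$. So an orbit spends a proportion $O(1/N_n)$ of $[0,t_n]$ in each strip. By Lemma \ref{spacer}(i), changing one free variable changes $Z$ by $O(1/N_n)$.

Next we estimate $\mathbb EZ$. For all $s\in[0,t_n]$ outside a proportion $O(1/n)$, there is a free index $i$ with
\[
N_n\{\kappa_n\cdot T_0^sy\}\in[i+2/n,\ i+1-2/n].
\]
The free variables change $S_u\ph(y)$ by at most $n$. They therefore move this coordinate by at most $2nN_n/t_n<1/n$. So $G_{n,i}(T^sy)=n$, whatever their values. By \eqref{ue} we also have $\|\kappa_n\cdot(T^sy-T^sx)\|\ge c/2$, and so $G_{n,i}(T^sx)=0$. Integrate first in $\xi_{n,i}$, applying Lemma \ref{spacer}(i) to $x$ and Lemma \ref{spacer}(ii) to $y$. The integrand of $Z$ at time $s$ then has expectation $o(1)$. Thus $\mathbb EZ=o(1)$.

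By \eqref{mcd}, for every $\e>0$ there is $c'>0$ such that $\mathbb P(|Z|>\e)\le2e^{-c'N_n}$ for large $n$. It remains to treat all pairs at once. By \eqref{shear}, for $0\le s\le t_n$,
\[
\operatorname{dist}(T^sx,T^sx')\lesssim t_n\operatorname{dist}(x,x')^{\min(r,1)} .
\]
So it suffices to consider a net of $t_n^{O(1)}$ admissible pairs. Since $N_n=\lfloor\log^2t_n\rfloor$ and $\log t_n\ge n$, the series $\sum_nt_n^{O(1)}e^{-c'N_n}$ converges. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of {\rm(P.4)}]
Fix values of the variables for which Lemma \ref{allpairs} holds. Let $\nu\ne\mu\times\mu$ be an ergodic self-joining, and choose continuous $f,g$ with $\nu(g\otimes f)\neq\mu(g)\mu(f)$. The averages in Lemma \ref{allpairs} tend to $\nu(g\otimes f)$ for $\nu$-almost every pair. For such a pair and any $c>0$, the inequality $\|\kappa_n\cdot(y-x)\|\ge c$ can hold for only finitely many $n$.
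\end{proof}

This completes the proof of Proposition \ref{P}, and hence of Theorem \ref{main}.

\section{Rank one for frequencies of Roth type.}\label{secrank}

Let $\om=(\alpha,1)$ be of Roth type. Then $\HH_r=\TT^D$ for $r>d$, so $r_\om\le d$. For each $r<d$ we now construct a mixing rank one time change of class $C^r$. By Theorem \ref{main}(b), this also proves that $r_\om\ge d$. Fix $0<\eta<1/10$ such that
\begin{equation}\label{eta}
(1+5\eta)(1+2\eta)\,r<d .
\end{equation}

\subsection{Towers for the translation.}
The transference theorems \cite[Ch.~V]{Ca} give the following consequences of the Roth condition, as $w\to0$.
\begin{itemize}
\item Every integer $l\neq0$ with $\operatorname{dist}(l\alpha,\ZZ^d)\le w$ satisfies $|l|\ge w^{-d+o(1)}$.
\item Every orbit of $R_\alpha$ enters every cube of side $w$ within time $w^{-d+o(1)}$.
\end{itemize}

\begin{lemm}\label{tower}
For each large integer $h$ there is a finite family $\CC$ of half-open cubes in $\TT^d$, with a common side $w$, such that:
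\begin{enumerate}
\item[(i)] $h^{-(1+2\eta)/d}\le w\le h^{-(1+\eta)/d}$;
\item[(ii)] the union of the cubes has diameter $O(h^{-(1-\eta)/d})$;
\item[(iii)] the cubes $C+l\alpha$, for $C\in\CC$ and $0\le l<h$, are pairwise disjoint, and their total measure tends to $1$ as $h\to\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $U$ be a cube of side $h^{-(1+\eta)/d}$. All first return times to $U$ are $h^{1+\eta+o(1)}$. Up to the largest of them, only $h^{o(1)}$ translates $U-l\alpha$ meet $U$. Cut $U$ into $\lfloor h^{\eta/d}\rfloor^d$ equal cubes, and discard those that meet the boundary of one of these translates. The discarded proportion is at most $h^{-\eta/d+o(1)}$. The return time is constant on each remaining cube. The columns over these cubes, in the first return skyscraper of $U$, have total measure $1-o(1)$.

Fix a cube $V$ of side $h^{-(1-\eta)/d}$. Climb each column until a level meets $V$, which takes at most $h^{1-\eta+o(1)}$ steps. If at least $h$ levels remain, put this level in $\CC$, move up $h$ levels, and repeat. The unused levels form a proportion at most $h^{-\eta+o(1)}$ of the column.
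\end{proof}

\subsection{The time change.}
Let $h_2$ be a large integer. For $n\ge3$ put
\[
h_n=\lfloor h_{n-1}^{1+5\eta}\rfloor,\qquad\ell_n=h_{n-1}^{1+\eta/4},
\]
and let $\CC_n$ and $w_n$ be given by Lemma \ref{tower} for $h=h_n$. Identify $\TT^d$ with $\TT^d\times\{0\}$. The \emph{boxes}
\[
\widehat C=\{x+s\om:\ x\in C,\ 0\le s<h_n\},\qquad C\in\CC_n,
\]
are disjoint, and their total measure tends to $1$. For $0\le i<\lfloor h_n/\ell_n\rfloor$, the $i$-th \emph{floor} is the set of points, in all the boxes, whose height $s$ lies in $[i\ell_n,(i+1)\ell_n)$. Each box and each floor has measure at most $h_n^{-\eta}$.

Let $\chi_C$ be the product of the functions $\beta_n$ in the normalized coordinates of the cube $C$. For $x\in C\in\CC_n$ and $0\le s<h_n$ define
\[
G_C(x+s\om)=n\chi_C(x)\beta_n(s/h_n),\qquad G_i(x+s\om)=n\chi_C(x)\beta_n(s/\ell_n-i).
\]
Extend $G_C$ by zero outside $\widehat C$, and $G_i$ by zero outside the $i$-th floor. The functions $G_i$ insert the same spacers in all the boxes, while the $G_C$ shift whole boxes relative to one another. Using independent variables, uniform on $[0,1]$, set
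\[
\Gamma_n=\sum_C\xi_{n,C}\,G_C+\sum_i\xi_{n,i}\,G_i,\qquad\ph=1+\sum_{n\ge3}\partial_\om\Gamma_n .
\]
We have
\begin{equation}\label{gamma}
\begin{gathered}
0\le\Gamma_n\le2n,\qquad\operatorname{Lip}\Gamma_n\lesssim n^2/w_n,\\
\|\partial_\om\Gamma_n\|_{C^0}\lesssim n^2/\ell_n,\qquad\|\partial_\om\Gamma_n\|_{C^r}\lesssim n^{r+2}\ell_n^{-1}w_n^{-r}.
\end{gathered}
\end{equation}
By \eqref{eta}, the last bounds have a small sum when $h_2$ is large. So $\ph$ is of class $C^r$, and it ranges over a compact family $\FF$ as in Section \ref{prel}.

\subsection{Proof of the rank one property.}
We follow the criterion of \cite[\S2.2]{F2}, which asks that the ergodic integrals be almost constant on the base of a tower. Put $h_n'=(1-2/n)h_n$ and
\[
B_n=\{x+(h_n/n)\om:\ x\in C\in\CC_n,\ \chi_C(x)=1\}.
\]
Let $y,y'\in B_n$ and $0\le u\le h_n'$. The difference $\Gamma_n(y+u\om)-\Gamma_n(y)$ does not depend on $y$. Indeed, each $G_C$ is constant along this orbit segment, and the values of the $G_i$ depend only on the height. For the other indices we use \eqref{gamma}, and get
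\[
|S_u\ph(y)-S_u\ph(y')|\lesssim h_n^{-(1-\eta)/d}\sum_{m<n}\frac{m^2}{w_m}+h_n\sum_{m>n}\frac{m^2}{\ell_m}.
\]
The right-hand side tends to $0$, because $(1+5\eta)(1-\eta)>1+2\eta$ and $\ell_{n+1}=h_n^{1+\eta/4}$.

Let $H_n=\min_{y\in B_n}S_{h_n'}\ph(y)$. The levels $T^tB_n$, for $0\le t<H_n$, are disjoint. Their diameters tend uniformly to $0$, by the estimate above and Lemma \ref{tower}(ii). Their union contains $B_n+[0,h_n'-1]\om$ for large $n$, so its measure tends to $1$. By \S\ref{defrank}, $T$ is of rank one for all values of the variables.

\subsection{Proof of mixing.}
Fix continuous functions $f,g$ and put
\[
Z_t=\int g(x)f(T^tx)\,dx .
\]
Given a large $t$, choose $n$ with $h_{n-1}^{1+\eta/2}\le t<h_n^{1+\eta/2}$. We condition on all the variables whose index is different from $n$. For $0\le u\le2t$, \eqref{gamma} gives
\[
|S_u\ph-u|\lesssim\sum_{m\le n+1}m+t\sum_{m\ge n+2}m^2/\ell_m\lesssim n^2 .
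\]
Hence $T^tx=x+u\om$ with $u=t+O(n^2)$, whatever the values of the variables. Note that $n^2=o(\ell_n/n)$.

By Lemma \ref{spacer}(i), the variable attached to a box or a floor $X$ affects $T^tx$ only if $x\in X$, or if $x+u\om\in X$ for some $u=t+O(n^2)$. These points form a set of measure $O(\operatorname{Leb}X)$. So \eqref{mcd} applies to $Z_t$ with
\[
\sum d_i^2\lesssim h_n^{-\eta}\le t^{-\eta/2}.
\]

To compute the expectation, consider the points $x$ for which $x+t\om=x'+s\om$, where $x'\in C\in\CC_n$, $\chi_C(x')=1$, and both $s/h_n$ and $s/\ell_n-i$ lie in $[2/n,1-2/n]$ for some $i$. These points form a set of measure $1-o(1)$. For each of them,
\[
G_C(T^tx)=G_i(T^tx)=n
\]
for all values of the variables. We claim that $G_C(x)=0$ or $G_i(x)=0$.

If $x\notin\widehat C$, then $G_C(x)=0$. Otherwise $x=x''+s''\om$ with $x''\in C$ and $0\le s''<h_n$. Then $l=s''+t-s$ is an integer, and $x''+l\alpha=x'$. We have $|l|\le2h_n^{1+\eta/2}$, while return times to $C$ are at least $h_n^{1+\eta-o(1)}$. So $l=0$. Thus $s-s''=t>\ell_n$, and $G_i(x)=0$. This proves the claim.

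In either case Lemma \ref{spacer}(ii) applies to one of the variables, and gives $\mathbb Ef(T^tx)=\mu(f)+o(1)$. Here we use that the variables of index $n$ change $\mu(f)$ by $o(1)$. Hence
\[
\mathbb EZ_t=\mu(f)\int g\,dx+o(1).
\]
By \eqref{mcd} and the Borel--Cantelli lemma, almost surely $Z_t\to\mu(f)\int g\,dx$ as $t\to\infty$ along $M^{-1}\ZZ$, for every integer $M\ge1$. Since $t\mapsto Z_t$ is uniformly continuous, the same limit holds along all $t\to\infty$. By separability, it holds almost surely for all continuous $f$ and $g$ at once. Replacing $g$ by $g\ph$ shows that $T$ is mixing. Theorem \ref{rankone} is proved. \qed

\end{document}
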